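\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[a4paper, total={6.8in, 9.9in}]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}{Proposition}[subsection]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{observation}{Observation}[subsection]
\newtheorem{example}{Example}[subsection]
\newtheorem{note}{Note}[subsection]
\newtheorem{subroutine}{Subroutine}

\newcommand{\Input}{\item[\textbf{Input:}]}
\newcommand{\Output}{\item[\textbf{Output:}]}
\newcommand{\Zp}{\mathbb{Z}_{\geq0}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\yin}{y^{\mathrm{in}}}
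\newcommand{\yout}{y^{\mathrm{out}}}
\DeclareMathOperator{\df}{def}

\title{Almost-Linear-Time Algorithms for\\Augmenting the Arc-Connectivity of Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a digraph with integer capacities and a target $k$, we consider the problem of making the digraph $k$-arc-connected by adding as few arcs as possible.
The undirected analogue can be solved in near-linear time.
For capacitated digraphs with $n$ vertices and $m$ arcs, the best known bound has been $O(n^2m\log(n^2/m))$, proved by Gabow in 1994.

We give a randomized algorithm based on spanning trees that saturate the deficient sets, centroid decomposition, and random splitting-off.
For polynomially bounded capacities and $k$, it makes $O(\log^4n)$ maximum-flow computations and therefore runs in $(m+n)^{1+o(1)}$ time.
With high probability, it returns an exact integral optimum, which also minimizes any prescribed nonnegative vertex-induced cost.
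Within the same time, we compute a complete splitting-off at a vertex that preserves $k$-arc-connectivity among the other vertices, as guaranteed by Mader's theorem.
\end{abstract}

\section{Introduction}

Let $D=(V,A)$ be a loopless digraph with $n\geq2$ vertices and $m$ arcs, in which an arc $e$ of capacity $c(e)\in\Zp$ stands for $c(e)$ parallel arcs.
We write $\varrho_D(X)$ for the total capacity of the arcs entering $X\subseteq V$, and we call $X$ \emph{proper} if $\emptyset\neq X\neq V$.
For a positive integer $k$, the digraph is \emph{$k$-arc-connected} if $\varrho_D(X)\geq k$ for every proper set $X$.
For $y:V\times V\to\Zp$, let $D+y$ be obtained by adding an arc $uv$ of capacity $y(u,v)$ for all $u\neq v$, and let $|y|$ be the sum of the values of $y$.
We call $y$ an \emph{augmentation} if $D+y$ is $k$-arc-connected, and we denote the minimum of $|y|$ over all augmentations by $\gamma(D,k)$.

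\smallskip
Connectivity augmentation is one of the few network design problems that can be solved exactly in polynomial time.
Eswaran and Tarjan~\cite{eswaran} settled the case $k=1$, Watanabe and Nakamura~\cite{watanabe} the undirected problem for all $k$, and Frank~\cite{frank} the directed problem for all $k$.
Frank's method has two phases.
First, a new vertex is attached to the digraph by as few arcs as possible, so that there are $k$ arc-disjoint paths from any original vertex to any other.
Second, the new vertex is \emph{split off}: its entering arcs are paired with its leaving arcs, and each pair is replaced by a single arc.
By a theorem of Mader~\cite{mader}, some pairing preserves the connectivity.
The method also handles \emph{vertex-induced costs}, where a new arc $uv$ costs $\alpha(u)+\beta(v)$ for given nonnegative functions $\alpha$ and $\beta$.

\smallskip
We study how fast the \emph{augmentation problem} and the \emph{splitting-off problem} can be solved when $k$ is part of the input.
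We assume that $k$ and all capacities are bounded by a polynomial in $n$; larger values are discussed in Note~\ref{note:large}.
An event holds \emph{with high probability} if it fails with probability at most $n^{-C}$, where $C$ is a constant of our choice and $n$ always refers to the original input.

\subsection{Historical algorithms}

\paragraph{Undirected graphs.}
Bencz\'ur and Karger~\cite{benczur} solved the capacitated undirected problem in randomized $\widetilde O(n^2)$ time.
Cen, Li and Panigrahi reduced augmentation and splitting-off to polylogarithmically many maximum flows~\cite{clp1} and later obtained randomized $\widetilde O(m)$-time algorithms~\cite{clp2}.
These algorithms work with the extreme sets of the graph, which form a laminar family because the cut function is symmetric.
The corresponding sets of a digraph may cross.

\paragraph{Digraphs.}
Gabow~\cite{gabow} improved Frank's algorithm to $O(n^2m\log(n^2/m))$ time for capacitated digraphs.
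For unit capacities, he obtained the bound $O(kd(m+dn)\log n)$, where $d$ is the required increase in connectivity.
Arkhipov and Kolmogorov~\cite{ak} recently carried out the first phase for unit capacities in $O(kdm\log n)$ time by packing $k$ forests under indegree bounds.
This is also their total running time for Eulerian digraphs, while for general digraphs the time for splitting-off remains a separate term.
To our knowledge, Gabow's capacitated bound has not been improved; see the overview in~\cite{ak}.

\paragraph{Minimum cuts and partitions.}
Deciding whether $\gamma(D,k)=0$ amounts to the directed minimum cut problem.
Cen et al.~\cite{cen} showed that a minimum cut crossed only once by a given arborescence can be found by centroid decomposition and maximum flows.
An almost-linear algorithm for directed minimum cut was found very recently by Fleischmann, Li, Saranurak and Wang~\cite{flsw}.
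Chandrasekaran and Sagar~\cite{cs} then reduced the strength and the canonical cut hierarchy of an undirected graph to maximum flow.
Augmentation requires more than a single cut or a partition of an undirected graph, since the new arcs must cover all deficient cuts of a digraph at once.

\paragraph{Sparse graphs.}
Our starting point is the algorithm of De\'ak and Madarasi~\cite{dm} for recognizing $(k,\ell)$-sparse graphs with fixed $k$ and $\ell$.
They use indegree-bounded orientations to pass between the number of edges inside a set and the number of arcs entering it.
They observe that every violating set is \emph{saturated} by a member of a forest decomposition, that is, it induces a subtree of that forest.
A centroid decomposition then replaces $n$ rooted problems on the whole graph by $O(\log n)$ levels of rooted problems on disjoint pieces.

\subsection{Our contribution}

We solve the splitting-off problem (Theorem~\ref{thm:split}) and the augmentation problem, including its version with vertex-induced costs (Theorem~\ref{thm:main}), in $(m+n)^{1+o(1)}$ time.
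Both algorithms are Monte Carlo and return exact integral solutions with high probability.
The only results we use without proof are Mader's theorem, an almost-linear maximum-flow algorithm, and standard tools for trees.

Our main subroutine finds disjoint sets $X$ maximizing $\sum_X(k-\varrho_D(X))$.
We apply the idea of~\cite{dm} in the opposite direction and turn this connectivity question into a counting question.
If a spanning tree saturates the optimal sets, then one maximum flow, in a network built on its centroid decomposition, solves the problem.
For large $k$, we cannot afford a decomposition into $k$ forests to supply this tree.
Instead, we show that if the tree is unsuitable, then the same flow describes random edge exchanges that improve it in expectation.
The subroutine also yields minimum cuts of digraphs and the strength of graphs.
Almost-linear bounds for these two special cases are due to~\cite{flsw,cs}, and we claim no novelty for them.

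For splitting-off, we pair the arcs at the new vertex at random and discard the pairs that lie in certain overloaded sets.
We prove that a constant fraction of the pairs survives in expectation, so $O(\log n)$ rounds suffice.

\paragraph{Summary of running times.}
Table~\ref{tab:main} compares the bounds.
For unit capacities and constant $k$, the earlier algorithms remain faster, and they are deterministic.

\begin{table}[H]
\centering
\caption{Running times for arc-connectivity augmentation of digraphs, for $m\geq n$.}
\label{tab:main}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lll@{}}
\toprule
Input & Old bounds & New bounds\\
\midrule
Capacitated & $O(n^2m\log(n^2/m))$~\cite{gabow} & $m^{1+o(1)}$\\
Unit capacities & $O(kd(m+dn)\log n)$~\cite{gabow} & $m^{1+o(1)}$\\
Unit capacities, Eulerian & $O(kdm\log n)$~\cite{ak} & $m^{1+o(1)}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Structural and algorithmic preliminaries}

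A \emph{subpartition} of a set is a possibly empty family of pairwise disjoint nonempty subsets.
The \emph{deficiency} of a nonempty set $X$ is $k-\varrho_D(X)$, and $X$ is \emph{deficient} if this number is positive.
For a subpartition $\cX$, let $\df(\cX)$ be the sum of the deficiencies of its members.
For a vector $b$ on $V$, we write $b(X)=\sum_{v\in X}b(v)$.

\subsection{Running-time primitives}

We use three subroutines.
The last two rely on Theorem~\ref{thm:def}, whose proof uses only the first.

\begin{subroutine}\textsc{MaxFlow}$(\cN)$
\begin{description}[nosep]
\item[Input.] A network $\cN$ with $O(m+n\log n)$ nodes and arcs and polynomially bounded integer capacities.
\item[Output.] An integral maximum flow and a minimum cut.
\item[Implementation.] We denote the running time by $T_{MF}$ and assume that $T_{MF}=\Omega(m+n\log n)$.
The deterministic algorithm of van den Brand et al.~\cite{brand} gives $T_{MF}=(m+n)^{1+o(1)}$.
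\end{description}
\end{subroutine}

\begin{subroutine}\textsc{RootedDeficiency}$_k(D,b,r)$
\begin{description}[nosep]
\item[Input.] A digraph $D$, a vector $b:V\to\Zp$, and a root $r\in V$.
\item[Output.] A subpartition $\cX$ of $V-r$ that maximizes $\sum_{X\in\cX}(k-\varrho_D(X)-b(X))$ and, subject to this, covers the fewest vertices.
\item[Implementation.] Multiply $k$ and all capacities by $n$, delete the arcs entering $r$, and add an arc $rv$ of capacity $nb(v)+1$ for each $v\neq r$.
A set $X\subseteq V-r$ now has deficiency $n(k-\varrho_D(X)-b(X))-|X|$.
Since fewer than $n$ vertices can be covered, this encodes both objectives.
Compute a subpartition of $V$ of maximum deficiency by Theorem~\ref{thm:def}, and discard the member containing $r$.
The remainder is optimal among the subpartitions of $V-r$, because $\{r\}$ can be added to any of them and no set has larger deficiency than $\{r\}$.
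The running time is $O(T_{MF}\log^2n)$.
\end{description}
\end{subroutine}

\begin{subroutine}\textsc{MinSuperset}$(D,b,r)$
\begin{description}[nosep]
\item[Input.] A digraph $D$, a vector $b:V\to\Zp$, and a root $r\in V$.
\item[Output.] A proper set $X\ni r$ that minimizes $\varrho_D(X)+b(X)$ and, subject to this, minimizes $|X|$.
\item[Implementation.] Let $D'$ be the reverse of $D$ with its capacities multiplied by $n$, and let $\mu(v)=nb(v)+1$.
In terms of $Y=V\setminus X$, we must minimize $g(Y)=\varrho_{D'}(Y)-\mu(Y)$ over the nonempty subsets of $V-r$.
Add a sink $t$ to $D'$, with an arc $vt$ of capacity $\mu(v)$ for each $v\neq r$, and compute a maximum $r$-$t$ flow.
The cut with sink side $Y+t$ has capacity $g(Y)+\mu(V-r)$.
If the flow value is below $\mu(V-r)$, then a minimum cut gives a nonempty optimal $Y$.
Otherwise, the net flow into each $Y$ along the arcs of $D'$ is $\mu(Y)$, so the residual digraph $D''$ on $V$ satisfies $\varrho_{D''}(Y)=g(Y)$.
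By binary search, find the least $k'\geq1$ for which \textsc{RootedDeficiency}$_{k'}(D'',0,r)$ is nonempty.
Each of its members has indegree $k'-1$ in $D''$ and is optimal.
The running time is $O(T_{MF}\log^3n)$.
\end{description}
\end{subroutine}

\begin{note}
The last two subroutines are correct with high probability, and we call them polynomially many times.
In Sections~\ref{sec:cover}--\ref{sec:main}, we therefore analyze an ideal execution in which every wrong answer is replaced by a correct one.
The real execution agrees with it with high probability, and we abort it if it exceeds the stated time bound.
Every digraph we construct has $O(m+n\log n)$ arcs, so the same $T_{MF}$ applies throughout.
\end{note}

\subsection{Structural preliminaries}

We begin with a capacitated form of the correspondence between entering and induced arcs that underlies~\cite{dm} and the min-max theorem of~\cite{ak}.
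For $x:A\to\mathbb{R}_{\geq0}$, let $i_x(X)$ be the sum of $x$ over the arcs with both ends in $X$.

\begin{lemma}\label{lem:count}
Let $0\leq x\leq c$, and suppose that the sum of $x$ over the arcs entering any vertex is at most $k$.
Then every subpartition $\cX$ of $V$ satisfies
\[
\sum_{X\in\cX}i_x(X)\;\geq\;k\sum_{X\in\cX}(|X|-1)+x(A)-\bigl(kn-\df(\cX)\bigr).
\]
\end{lemma}

\begin{proof}
An arc induced by no member of $\cX$ either enters a member or has an uncovered head.
Hence the sum of $x$ over these arcs is at most
\[
\sum_{X\in\cX}\varrho_D(X)+k\Bigl(n-\sum_{X\in\cX}|X|\Bigr)=kn-\df(\cX)-k\sum_{X\in\cX}(|X|-1).\qedhere
\]
\end{proof}

Next, we describe the arcs at the new vertex of Frank's method by two vectors.

\begin{definition}
For $b:V\to\Zp$, the \emph{slack} of $X\subseteq V$ is $\sigma(X)=\varrho_D(X)+b(X)-k$.
A proper set of slack $0$ is \emph{tight}.
We call $b$ an \emph{in-cover} if every proper set has nonnegative slack.
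An \emph{out-cover} is an in-cover of the reverse digraph $D^{\mathrm{rev}}$.
A pair $(a,b)$ is \emph{feasible} if $a$ is an out-cover, $b$ is an in-cover, and $a(V)=b(V)$.
\end{definition}

Since $\sigma$ is submodular,
\begin{equation}\label{eq:uncross}
\sigma(X\cup Y)\leq\sigma(X)+\sigma(Y)\qquad\text{whenever }\sigma(X\cap Y)\geq0.
\end{equation}

Add a vertex $s$ to $D$, with arcs $vs$ of capacity $a(v)$ and arcs $sv$ of capacity $b(v)$.
By Menger's theorem, $(a,b)$ is feasible exactly when $s$ has equal indegree and outdegree and there are $k$ arc-disjoint paths from any vertex of $V$ to any other.
For $y:V\times V\to\Zp$, put
\[
\yout(u)=\sum_{v\in V}y(u,v),\qquad \yin(v)=\sum_{u\in V}y(u,v),\qquad y[X]=\sum_{u,v\in X}y(u,v).
\]
Pairs with $u=v$ are allowed.
A pair $(u,v)$ is \emph{inside} $X$ if $u,v\in X$.
A \emph{complete splitting} of $(a,b)$ is an augmentation $y$ with $\yout=a$ and $\yin=b$, and the splitting-off problem asks for one.

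\begin{theorem}[Mader~\cite{mader}; see also~\cite{frank}]\label{thm:mader}
Every feasible pair has a complete splitting.
\end{theorem}

\begin{observation}\label{obs:split}
The slack of $X$ with respect to $D+y$ and $b-\yin$ is $\sigma(X)-y[X]$.
In particular, a complete splitting $y^*$ satisfies $y^*[X]\leq\sigma(X)$ for every proper set $X$.
\end{observation}

\begin{proof}
We have $\varrho_{D+y}(X)=\varrho_D(X)+\yin(X)-y[X]$.
For a complete splitting, the new slack is $\varrho_{D+y^*}(X)-k\geq0$.
\end{proof}

\begin{lemma}\label{lem:three}
Let $(a,b)$ be feasible, and let $X_1,X_2,X_3$ be proper sets such that the union of any two is $V$.
Then $\sigma(X_1)+\sigma(X_2)+\sigma(X_3)\geq b(V)$.
\end{lemma}

\begin{proof}
The three complements are pairwise disjoint, so every pair of vertices is inside some $X_i$.
For a complete splitting $y^*$, we obtain $b(V)=|y^*|\leq\sum_iy^*[X_i]\leq\sum_i\sigma(X_i)$.
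\end{proof}

\section{Augmentation algorithms}

\subsection{Subpartitions of maximum deficiency}\label{sec:def}

Let $\Delta$ be the maximum deficiency of a subpartition of $V$.
For the analysis, we fix a subpartition $\cX^*$ with $\df(\cX^*)=\Delta$.
The algorithm maintains a tree $T$ on $V$, whose edges need not correspond to arcs of $D$.
Let $i_T(X)$ be the number of its edges induced by $X$.

\begin{definition}
As in~\cite{dm}, the tree $T$ \emph{saturates} $X$ if $i_T(X)=|X|-1$.
The \emph{potential} of $T$ is
\[
\Phi(T)=\sum_{X\in\cX^*}\bigl(|X|-1-i_T(X)\bigr).
\]
\end{definition}

The potential is an integer between $0$ and $n$, and it vanishes exactly when $T$ saturates every member of $\cX^*$.

The centroid decomposition of $T$ removes a vertex that leaves components of at most half the size, and then recurses on these components.
Each vertex $z$ is removed from exactly one subtree, whose vertex set we call the \emph{piece} $V_z$.
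The pieces lie on $L=\lfloor\log_2n\rfloor+1$ levels, some of which may be empty, and the pieces on one level are disjoint.
The \emph{branches} of $V_z$ are $\{z\}$ and the components of $T[V_z]-z$.
For $u\in V_z-z$, let $p_z(u)$ be the neighbor of $u$ on the tree path from $u$ to $z$.
For each arc $e\in A$, there is a unique vertex $z(e)$ such that the ends of $e$ lie in different branches of $V_{z(e)}$.

\begin{definition}
The network $\cN(T)$ has a source, a sink, and a node for each vertex $v\in V$, each arc $e\in A$, and each edge $f$ of $T$.
For each $z\in V$ and $u\in V_z-z$, it also has a node $[u,z]$, through which at most $k$ units may flow.
Its arcs are the following:
\begin{itemize}[nosep]
\item from the source to each $v\in V$, with capacity $k$;
\item from $v$ to each $e\in A$ with head $v$, with capacity $c(e)$;
\item from $e$ to $[u,z(e)]$ for each end $u\neq z(e)$ of $e$, with infinite capacity;
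\item from $[u,z]$ to the tree edge $up_z(u)$, and to $[p_z(u),z]$ if $p_z(u)\neq z$, with infinite capacity;
\item from each tree edge to the sink, with capacity $k$.
\end{itemize}
\end{definition}

\paragraph{Implementation details for $\cN(T)$.}
We realize $[u,z]$ as an entry node and an exit node joined by an arc of capacity $k$, and we use $kn+1$ in place of infinity.
The vertex $z(e)$ is a lowest common ancestor in the recursion tree, so it can be found in constant time~\cite{harel}.
The network has size $O(m+n\log n)$ and is built within this time.

\medskip
The next lemma shows that one maximum flow suffices once the tree saturates the optimal sets.

\begin{lemma}\label{lem:cut}
Let $F$ be the maximum flow value of $\cN(T)$.
\begin{enumerate}[label=(\roman*),nosep]
\item From a minimum cut, we can compute in linear time a subpartition $\cX$ with $\df(\cX)\geq kn-F$.
In particular, $F\geq kn-\Delta$.
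\item If $\Phi(T)=0$, then this subpartition has deficiency $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Define a multigraph $H$ on $V$ as follows.
It contains every tree edge on the source side of the cut, and it contains an edge $uz$ whenever the arc joining the entry and the exit of $[u,z]$ is cut.
Each edge of $H$ accounts for a different cut arc of capacity $k$.

We claim that if the entry of $[u,z]$ is on the source side, then $u$ and $z$ are connected in $H$.
We use induction on their distance in $T$.
If the exit is on the sink side, then $uz$ is an edge of $H$.
Otherwise, as no infinite arc is cut, $up_z(u)$ is an edge of $H$, and either $p_z(u)=z$ or the entry of $[p_z(u),z]$ is on the source side.
This proves the claim.
Consequently, if the node $e\in A$ is on the source side, then both ends of $e$ are connected to $z(e)$ in $H$.

Let $H$ have $q$ components, and let $\cX$ consist of those whose vertices all lie on the source side.
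Each of the other $q-|\cX|$ components contains a vertex whose arc from the source is cut.
If $e\in A$ enters a member of $\cX$, then its head is on the source side and the node $e$ is not, which contributes $c(e)$ to the cut.
Since $H$ has at least $n-q$ edges,
\[
F\geq k(n-q)+k(q-|\cX|)+\sum_{X\in\cX}\varrho_D(X)=kn-\df(\cX).
\]

(ii) Let $x(e)$ be the amount of a maximum flow passing through the node $e$.
Then $x$ satisfies the assumptions of Lemma~\ref{lem:count}, and $x(A)=F$.
From $e$, only the tree edges on the path between the ends of $e$ are reachable.
If $T$ saturates $X$, then the flow through the arcs induced by $X$ thus reaches the sink through the $|X|-1$ tree edges induced by $X$, and so $i_x(X)\leq k(|X|-1)$.
Applied to $\cX^*$, Lemma~\ref{lem:count} now gives $F\leq kn-\Delta$.
By (i), we have $\df(\cX)\geq\Delta$.
\end{proof}

It remains to reduce the potential without knowing $\cX^*$.
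A \emph{segment} of the piece $V_z$ is a path
\[
e,\ [u_0,z],\ [u_1,z],\ \dots,\ [u_q,z],\ f
\]
in $\cN(T)$ from an arc of $D$ to a tree edge.
Here $z=z(e)$, the vertex $u_0$ is an end of $e$, we have $u_{i+1}=p_z(u_i)$, and $f=u_qp_z(u_q)$.
We regard the segment as a proposal to exchange $f$ for $e$.
Segments are \emph{compatible} if no two of them share a node $[u,z]$.

\begin{lemma}\label{lem:round}
Given a flow $x$ in $\cN(T)$ and a piece $V_z$, we can sample a family of compatible segments of $V_z$ that uses each network arc $\xi$ entering or leaving a node $[u,z]$ with probability exactly $x(\xi)/k$.
The time is linear in the number of these arcs.
\end{lemma}

\begin{proof}
We grow the segments backwards, visiting the nodes $[u,z]$ in order of increasing distance of $u$ from $z$.
Let $x_1$ be the flow from $[u,z]$ to $[p_z(u),z]$, with $x_1=0$ if $p_z(u)=z$, and let $x_2$ be the flow from $[u,z]$ to its tree edge.
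Then $x_1+x_2\leq k$.
If no segment has been extended to $[u,z]$, then with probability $x_2/(k-x_1)$ we start one, consisting of $[u,z]$ and its tree edge.
If $[u,z]$ now lies on a segment, then we extend this segment by one arc entering $[u,z]$, chosen with probability proportional to its flow.
A segment is finished when it reaches a node $e\in A$.

The segments are compatible by construction.
By induction, a segment is extended to $[u,z]$ with probability $x_1/k$, so one is started there with probability $x_2/k$.
Hence $[u,z]$ lies on a segment with probability $(x_1+x_2)/k$.
By flow conservation, each arc $\xi$ entering it is then used with probability $x(\xi)/k$.
\end{proof}

We carry out a random subset of the proposals on one level, as shown below.
Random exchanges with prescribed expectations are familiar from swap rounding~\cite{cvz}.

\begin{algorithm}[H]
\caption{Exchange}\label{alg:exchange}
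\begin{algorithmic}[1]
\Input A tree $T$ on $V$ and a maximum flow $x$ in $\cN(T)$.
\Output A random tree $T'$ on $V$.
\Procedure{Exchange}{$T,x$}
\State $T'\gets T$; choose one of the $L$ levels uniformly at random
\For{each piece $V_z$ on this level}
\State sample compatible segments of $V_z$ by Lemma~\ref{lem:round}
\State declare each branch of $V_z$ \emph{movable} or \emph{fixed} by an independent fair coin
\For{each sampled segment $e,[u_0,z],\dots,[u_q,z],f$}
\If{$u_0$ is in a movable branch and the other end $v$ of $e$ is in a fixed branch}
\State delete $f$ from $T'$ and insert the edge $u_0v$ \Comment{Accept the segment}
\EndIf
\EndFor
\EndFor
\State \Return $T'$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{example}
Let $T$ be the path $v_1v_2v_3v_4v_5$, with centroid $v_3$, and let $e=v_1v_5$.
The segment $e,[v_1,v_3],[v_2,v_3],v_2v_3$ is accepted if $\{v_1,v_2\}$ is movable and $\{v_4,v_5\}$ is fixed.
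The new tree is the path $v_2v_1v_5v_4v_3$.
Unlike $T$, it saturates $\{v_1,v_2,v_5\}$.
\end{example}

\begin{proposition}\label{prop:exchange}
The output $T'$ of Algorithm~\ref{alg:exchange} is a tree on $V$, and $\E[\Phi(T')]\leq\bigl(1-\frac1{4L}\bigr)\Phi(T)$.
\end{proposition}

\begin{proof}
Consider a piece $V_z$ on the chosen level, and let every $u\in V_z-z$ point to $p_z(u)$.
For each accepted segment, redirect $u_0$ to $v$ and $u_i$ to $u_{i-1}$ for $1\leq i\leq q$.
By compatibility, no vertex is redirected twice, and the new pointers are exactly the edges of $T'$ in $V_z$.
Only vertices of movable branches are redirected, so the pointers still lead from every vertex of a fixed branch to $z$.
From a redirected vertex, they lead along its segment into a fixed branch.
From any other vertex, they lead to $z$ or to a redirected vertex.
Thus the $|V_z|-1$ pointers form a tree on $V_z$.
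We have replaced disjoint subtrees of $T$ by trees on the same vertex sets, so $T'$ is a tree.

Let $x(e)$ and $x(f)$ denote the flow through the nodes $e$ and $f$.
Each level is chosen with probability $1/L$, and each sampled segment is accepted with probability $1/4$.
By Lemma~\ref{lem:round}, the expected number of insertions caused by $e$ is $x(e)/(4kL)$.
Likewise, $f$ is deleted with probability $x(f)/(4kL)\leq1/(4L)$.
Since $x(A)\geq kn-\Delta$ by Lemma~\ref{lem:cut}, Lemma~\ref{lem:count} yields
\[
\Phi(T)-\E[\Phi(T')]\;\geq\;\frac1{4kL}\sum_{X\in\cX^*}\bigl(i_x(X)-k\,i_T(X)\bigr)\;\geq\;\frac1{4L}\sum_{X\in\cX^*}\bigl(|X|-1-i_T(X)\bigr)=\frac{\Phi(T)}{4L}.\qedhere
\]
\end{proof}

\begin{algorithm}[H]
\caption{Maximum Deficiency}\label{alg:def}
\begin{algorithmic}[1]
\Input A digraph $D=(V,A)$.
\Output A subpartition of $V$ of maximum deficiency, with high probability.
\Procedure{MaxDeficiency$_k$}{$D$}
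\State $T\gets$ any tree on $V$
\For{$i\gets1,\dots,\lceil4L(C+1)\ln n\rceil$}
\State $x\gets$ a maximum flow in $\cN(T)$
\State $T\gets$ \Call{Exchange}{$T,x$}
\EndFor
\State \Return the subpartition obtained from a minimum cut of $\cN(T)$ by Lemma~\ref{lem:cut}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:def}
With high probability, Algorithm~\ref{alg:def} returns a subpartition of maximum deficiency.
It takes $O(T_{MF}\log^2n)$ time.
\end{theorem}

\begin{proof}
By Proposition~\ref{proposition:dummy}\label{proposition:dummy}\unskip
\end{proof}
\vspace{-2.2\baselineskip}
\begin{proof}[Details]
By Proposition~\ref{prop:exchange}, the expected potential of the final tree is at most $ne^{-(C+1)\ln n}=n^{-C}$.
The potential is a nonnegative integer, so it is $0$ with probability at least $1-n^{-C}$.
In that case, Lemma~\ref{lem:cut}(ii) applies.
Each of the $O(\log^2n)$ iterations takes $O(T_{MF})$ time.
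\end{proof}

\subsection{Computing the covers}\label{sec:cover}

We now turn optimal subpartitions into integral covers.
As in~\cite{ak}, we first treat the sets avoiding a root $r$ and adjust the value at $r$ afterwards.
The rooted problem is solved by restricting to and contracting tight sets, in the manner of the decomposition algorithm for polymatroids~\cite{fujishige}.

\begin{definition}
Let $P$ be an ordered list of distinct vertices of $V-r$.
A vector $b:V\to\Zp$ that vanishes outside $P$ is a \emph{greedy cover} for $(D,r,P)$ if
\begin{enumerate}[label=(\alph*),nosep]
\item $\sigma(X)\geq0$ for every nonempty $X\subseteq V-r$, and
\item every $v$ with $b(v)>0$ lies in a tight subset of $V-r$ that contains no vertex following $v$ in $P$.
\end{enumerate}
\end{definition}

By (a) and~\eqref{eq:uncross}, the union of two intersecting tight subsets of $V-r$ is tight.

\begin{algorithm}[H]
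\caption{Greedy Cover}\label{alg:cover}
\begin{algorithmic}[1]
\Input A digraph $D$, a root $r$, and a list $P$ that meets every deficient subset of $V-r$.
\Output A greedy cover for $(D,r,P)$.
\Procedure{GreedyCover$_k$}{$D,r,P$}
\State \textbf{if} $P=\emptyset$ \textbf{then return} $0$
\State \textbf{if} $P=(v)$ \textbf{then return} $b$ with $b(v)=\df(\textsc{RootedDeficiency}_k(D,0,r))$ and $b=0$ elsewhere
\State split $P$ into its first half $P_1$ and its second half $P_2$
\State $\cX\gets\textsc{RootedDeficiency}_k(D\text{ with }P_2\text{ contracted into }r,\,0,\,r)$
\For{$X\in\cX$}
\State $b_X\gets\textsc{GreedyCover}_k(D\text{ with }V\setminus X\text{ contracted into }r,\,r,\,P_1\cap X)$
\EndFor
\State $D'\gets D$ with each $X\in\cX$ contracted, and an arc of capacity $k-\varrho_D(X)$ added from $r$ to it
\State $b'\gets\textsc{GreedyCover}_k(D',r,P_2)$
\State \Return $b'+\sum_{X\in\cX}b_X$
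\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:cover}
Algorithm~\ref{alg:cover} returns a greedy cover in $O(T_{MF}\log^3n)$ time.
\end{proposition}

\begin{proof}
We use induction on $|P|$.
If $P=\emptyset$, then no subset of $V-r$ is deficient.
If $P=(v)$, then all deficient subsets contain $v$, so $b(v)$ is the largest deficiency of a single set, or $0$ if no set is deficient.
In both cases (a) and (b) hold.

Let $|P|\geq2$.
The family $\cX$ has maximum deficiency among the subpartitions of $(V-r)\setminus P_2$.
In particular, its members have nonnegative deficiency.
Every deficient subset of $X\in\cX$ meets $P_1\cap X$, so the call for $X$ is valid.
The support of $b_X$ is covered by disjoint tight subsets of $X$, whose deficiencies sum to $b_X(X)$.
The optimality of $\cX$ gives $b_X(X)\leq k-\varrho_D(X)$, and (a) gives the reverse inequality.
Hence $X$ is tight for the returned vector $b$.

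A vertex set of $D'-r$ corresponds to a set $Z\subseteq V-r$ that contains or avoids each member of $\cX$.
Its deficiency in $D'$ is the deficiency of $Z$ in $D$ minus the deficiencies of the members contained in $Z$.
If $Z$ avoids $P_2$, then this is nonpositive by the optimality of $\cX$.
Thus the last call is also valid.
Moreover, the slack of this set for $D'$ and $b'$ equals the slack $\sigma(Z)$ for $D$ and $b$, so $\sigma(Z)\geq0$.

Now let $Z\subseteq V-r$ be any nonempty set.
If $Z$ meets $X\in\cX$, then $\sigma(Z\cap X)\geq0$, and~\eqref{eq:uncross} gives $\sigma(Z\cup X)\leq\sigma(Z)$.
Adding all members that meet $Z$ produces a set of the form just considered, which proves (a).
Property (b) is inherited from the recursive calls, because their tight sets correspond to tight sets of $D$, the members of $\cX$ avoid $P_2$, and $P_1$ precedes $P_2$.

The recursion has $O(\log n)$ levels.
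In every call, we delete the arcs entering the root and merge the parallel arcs leaving it.
Every other arc is passed to at most one recursive call.
If the $j$th call on a level has $n_j$ vertices besides the root, then $\sum_j(n_j-1)\leq n$, since restricting to and contracting the members of $\cX$ preserves this sum.
At most $n$ calls on a level have a nonempty list.
Together they therefore have $O(n)$ vertices and $O(m+n)$ arcs.
We run their executions of Algorithm~\ref{alg:def} simultaneously, gluing their networks at the source and at the sink.
Each level then takes $O(T_{MF}\log^2n)$ time.
\end{proof}

The proof of the first property below is Frank's argument~\cite{frank}.

\begin{proposition}\label{prop:incover}
Given an ordering $v_1,\dots,v_n$ of $V$, we can compute in $O(T_{MF}\log^3n)$ time an in-cover $b$ such that
\begin{enumerate}[label=(\roman*),nosep]
\item $b(V)\leq\gamma(D,k)$, and
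\item $b(\{v_1,\dots,v_j\})\leq b'(\{v_1,\dots,v_j\})$ for every in-cover $b'$ and every $j<n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r=v_n$, and compute a greedy cover $b$ for the list $(v_1,\dots,v_{n-1})$.
Let $X_0=\textsc{MinSuperset}(D,b,r)$, and if $\sigma(X_0)<0$, raise $b(r)$ from $0$ to $-\sigma(X_0)$.
Now $b$ is an in-cover, and every vertex of its support lies in a tight set.

(i) Cover the support by as few tight sets as possible.
If they are pairwise disjoint, then $b(V)$ is the sum of their deficiencies, which is at most $\gamma(D,k)$.
Otherwise, two of them, $X$ and $Y$, intersect.
Then $X\cup Y=V$, since their union would otherwise be tight by~\eqref{eq:uncross}.
Every augmentation has at least $k-\varrho_D(X)=b(X)$ arcs leaving $V\setminus X$ and at least $b(Y)$ arcs leaving $V\setminus Y$.
These two sets are disjoint, so $b(V)\leq b(X)+b(Y)\leq\gamma(D,k)$.

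(ii) Let $Q=\{v_1,\dots,v_j\}$.
By (b), the part of the support lying in $Q$ is covered by disjoint tight subsets of $Q$.
Each such set $X$ satisfies $b(X)=k-\varrho_D(X)\leq b'(X)$, and summing gives $b(Q)\leq b'(Q)$.
\end{proof}

\subsection{Splitting off}\label{sec:split}

Let $(a,b)$ be a feasible pair, and let $W=a(V)=b(V)>0$.
Our goal is to find a large $y$ for which $(a-\yout,b-\yin)$ is feasible in $D+y$.
We first show how to make a candidate $y$ satisfy the condition on in-covers by deleting pairs from it.
By Observation~\ref{obs:split}, this condition requires the \emph{excess}
\[
h_y(X)=y[X]-\sigma(X)
\]
to be nonpositive on all proper sets.
The function $h_y$ is integer-valued and supermodular.

\begin{definition}
A proper set $X$ is \emph{critical} for $y$ if $h_y(X)>0$ and $h_y(Z)<h_y(X)$ for every nonempty $Z\subsetneq X$.
\end{definition}

\begin{observation}\label{obs:mono}
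If $X$ is critical for $y'$ and $y'\leq y$, then $X$ is critical for $y$.
\end{observation}

\begin{proof}
Passing from $y'$ to $y$ raises the excess of $X$ by at least as much as that of any subset of $X$.
\end{proof}

\begin{algorithm}[H]
\caption{Prune}\label{alg:prune}
\begin{algorithmic}[1]
\Input A digraph $D$, the in-cover $b$ of a feasible pair, and $y:V\times V\to\Zp$ with $\yin\leq b$.
\Output A function $y'\leq y$ for which no proper set has positive excess.
\Procedure{Prune$_k$}{$D,b,y$}
\State $r\gets$ any vertex
\State $\cX\gets\textsc{RootedDeficiency}_k(D+y,\,b-\yin,\,r)$
\State set $y$ to $0$ on all pairs inside members of $\cX$\label{line:first}
\Loop
\State $X\gets\textsc{MinSuperset}(D+y,\,b-\yin,\,r)$ \Comment{A set of largest excess containing $r$}
\State \textbf{if} $h_y(X)\leq0$ \textbf{then return} $y$
\State set $y$ to $0$ on all pairs inside $X$\label{line:second}
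\EndLoop
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:prune}
Suppose that $3(|y|-1)<W$.
Then Algorithm~\ref{alg:prune} is correct and calls \textsc{MinSuperset} at most three times.
Every pair it deletes is inside a set that is critical for the input $y$.
\end{proposition}

\begin{proof}
The family $\cX$ maximizes the total excess among the subpartitions of $V-r$.
Let $y_1$ be the function after line~\ref{line:first}, and suppose that $h_{y_1}(Z)>0$ for a nonempty set $Z\subseteq V-r$.
Let $Z'$ be the union of $Z$ and the members $Y_1,\dots,Y_q$ of $\cX$ that meet $Z$.
Then $y[Z']\geq y_1[Z]+\sum_jy[Y_j]$, and repeated use of~\eqref{eq:uncross} gives $\sigma(Z')\leq\sigma(Z)+\sum_j\sigma(Y_j)$.
Thus $h_y(Z')>\sum_jh_y(Y_j)$, contradicting the choice of $\cX$.
After line~\ref{line:first}, every proper set of positive excess therefore contains $r$, so the stopping test is correct.

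By the tie-breaking rules of the two subroutines, the members of $\cX$ and the sets used in line~\ref{line:second} are critical for the function current at the time.
For the latter sets, we also use that their nonempty subsets avoiding $r$ have nonpositive excess.
By Observation~\ref{obs:mono}, all these sets are critical for the input.

Let $X_i$ be the $i$th set used in line~\ref{line:second}, and let $y_i$ be the function for which it was computed.
For $i<j$, the function $y_j$ vanishes inside $X_i$, and $X_i\cap X_j$ is proper because it contains $r$.
By~\eqref{eq:uncross},
\[
h_{y_i}(X_i\cup X_j)\geq h_{y_i}(X_i)+h_{y_j}(X_j)>h_{y_i}(X_i).
\]
The choice of $X_i$ forces $X_i\cup X_j=V$.
Each $X_i$ has slack at most $|y|-1$, so Lemma~\ref{lem:three} shows that there are at most two of these sets.
\end{proof}

To show that many random pairs survive pruning, we need to know where a critical set can appear when one more pair is added.

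\begin{definition}
Let $t\geq0$.
A proper set $X$ is \emph{$t$-critical} for $y$ if $h_y(X)\geq-t$ and $h_y(Z)\leq h_y(X)+t$ for every nonempty $Z\subseteq X$.
\end{definition}

\begin{lemma}\label{lem:cluster}
Suppose that $3(|y|+tn)<W$.
Then there are three subpartitions of $V$, each consisting of proper sets of total slack at most $|y|+tn$, such that every $t$-critical set is contained in a member of one of them.
\end{lemma}

\begin{proof}
A \emph{cluster} is a set obtained from a $t$-critical set by repeatedly adding a $t$-critical set that meets and enlarges the current union.
When $X$ is added to a union $K$, supermodularity gives
\[
h_y(K\cup X)\geq h_y(K)+h_y(X)-h_y(K\cap X)\geq h_y(K)-t.
\]
A cluster $K$ is built from at most $|K|$ sets, so $h_y(K)\geq-t|K|$.
Equivalently, $\sigma(K)\leq y[K]+t|K|$.
Any family of disjoint clusters thus has total slack at most $|y|+tn$.

Fix a vertex $r$.
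Group the $t$-critical sets avoiding $r$ by the connected components of their intersection graph.
The unions of the groups are disjoint proper clusters, and they form the first subpartition.

If some $t$-critical set contains $r$, grow a cluster $K_1$ from it by adding $t$-critical sets containing $r$, for as long as one of them enlarges the union without making it equal to $V$.
Every $t$-critical set $X\ni r$ then satisfies $X\subseteq K_1$ or $X\cup K_1=V$.
If there are sets of the second kind, grow a proper cluster $K_2$ from them in the same way.
Then $K_1\cup K_2=V$.
A $t$-critical set $X\ni r$ contained in neither cluster would satisfy $X\cup K_1=X\cup K_2=V$.
Since $K_1$, $K_2$ and $X$ each have slack at most $|y|+tn$, this contradicts Lemma~\ref{lem:three}.
We take $\{K_1\}$ and $\{K_2\}$ as the other two subpartitions, using the empty family if the cluster does not exist.
\end{proof}

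We can now state the algorithm.
We set $\varepsilon=2^{-30}$ and make no attempt to optimize the constants.

\begin{algorithm}[H]
\caption{Split Off}\label{alg:split}
\begin{algorithmic}[1]
\Input A digraph $D$ and a feasible pair $(a,b)$.
\Output A complete splitting of $(a,b)$.
\Procedure{SplitOff$_k$}{$D,a,b$}
\While{$a(V)>0$}
\State $W\gets a(V)$;\quad $w\gets\lceil\varepsilon W/n\rceil$;\quad $N\gets1+\lfloor\varepsilon W/w\rfloor$
\State independently draw $u_1,\dots,u_N$ from the distribution $a/W$ and $v_1,\dots,v_N$ from $b/W$
\State call $i$ \emph{overloaded} if $w\,|\{j:u_j=u_i\}|>a(u_i)$ or $w\,|\{j:v_j=v_i\}|>b(v_i)$
\State $y\gets0$; add $w$ to $y(u_i,v_i)$ for each $i$ that is not overloaded
\State $y\gets\textsc{Prune}_k(D,b,y)$
\State $y\gets\textsc{Prune}_k(D^{\mathrm{rev}},a,y^{\mathrm{rev}})^{\mathrm{rev}}$ \Comment{Here $y^{\mathrm{rev}}(u,v)=y(v,u)$}
\State $D\gets D+y$;\quad $a\gets a-\yout$;\quad $b\gets b-\yin$\label{line:apply}
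\EndWhile
\State \Return the sum of the functions $y$ applied in line~\ref{line:apply}
\EndProcedure
\end{algorithmic}
\end{algorithm}

The parameters of a round satisfy
\begin{equation}\label{eq:param}
(w-1)n\leq\varepsilon W,\qquad (N-1)w\leq\varepsilon W\leq Nw,\qquad N\leq n+1.
\end{equation}
We analyze one sample while the others are held fixed, as in backwards analysis~\cite{seidel} and in the spirit of Karger's sampling theorem for matroids~\cite{karger}.

\begin{proposition}\label{prop:round}
Each round of Algorithm~\ref{alg:split} preserves feasibility and decreases $W$ by at least $2^{-27}\varepsilon W$ in expectation.
\end{proposition}

\begin{proof}
Omitting the overloaded samples ensures that $\yout\leq a$ and $\yin\leq b$.
By~\eqref{eq:param}, we have $|y|-1\leq(N-1)w+(w-1)\leq2\varepsilon W$, so Proposition~\ref{prop:prune} applies to both calls of \textsc{Prune}.
The second call only decreases $y$ and hence preserves the guarantee of the first.
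By Observation~\ref{obs:split}, the new pair is feasible.

Since $Nw\geq\varepsilon W$, it suffices to show that each sample $i$ survives with probability at least $2^{-27}$.

\emph{Overloading.}
The probability that $a(u_i)<w$ is at most $n(w-1)/W\leq\varepsilon$.
Suppose that $u_i=u$ with $a(u)\geq w$.
The first overloading condition then requires $u_j=u$ for at least $\lfloor a(u)/w\rfloor\geq a(u)/(2w)$ indices $j\neq i$.
The expected number of such indices is $(N-1)a(u)/W$.
By Markov's inequality, the condition holds with probability at most $2(N-1)w/W\leq2\varepsilon$.
The same estimates apply to $v_i$, so $i$ is overloaded with probability at most $6\varepsilon$.

\emph{Pruning.}
Fix all samples other than $i$.
Let $\tilde y$ give weight $w$ to each of them, overloaded or not, and let $\hat y$ be obtained from $\tilde y$ by adding weight $w$ on $(u_i,v_i)$.
Suppose that the first call of \textsc{Prune} deletes sample $i$.
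By Proposition~\ref{prop:prune} and Observation~\ref{obs:mono}, the pair $(u_i,v_i)$ is inside a set $X$ that is critical for $\hat y$.
Then $h_{\tilde y}(X)=h_{\hat y}(X)-w\geq1-w$, and every nonempty $Z\subsetneq X$ satisfies
\[
h_{\tilde y}(Z)\leq h_{\hat y}(Z)\leq h_{\hat y}(X)-1=h_{\tilde y}(X)+w-1.
\]
Thus $X$ is $(w-1)$-critical for $\tilde y$.
The same conclusion holds for the second call, with $D^{\mathrm{rev}}$ and $a$ in place of $D$ and $b$.

Apply Lemma~\ref{lem:cluster} to $\tilde y$ and $t=w-1$ in both settings.
By~\eqref{eq:param}, we obtain six subpartitions, each of total slack at most $2\varepsilon W$ in its own setting.
They do not depend on $(u_i,v_i)$.
Call a pair \emph{free} if it is inside no member of any of them.
We have shown that sample $i$ is not pruned if $(u_i,v_i)$ is free.

By Theorem~\ref{thm:mader}, there is a complete splitting $y^*$ of $(a,b)$.
By Observation~\ref{obs:split}, its weight on the pairs that are not free is at most $12\varepsilon W\leq W/2$.
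Color every member of each of the six subpartitions red or blue by an independent fair coin.
Let $R$ be the set of vertices in no blue member, and let $B$ be the set of vertices in no red member.
Every pair in $R\times B$ is free.
Conversely, for a free pair $(u,v)$, at most six members contain $u$, at most six contain $v$, and none contains both.
Hence $(u,v)\in R\times B$ with probability at least $2^{-12}$.
For some coloring, $y^*$ therefore has weight at least $2^{-13}W$ on $R\times B$.
For this coloring, $a(R)\geq2^{-13}W$ and $b(B)\geq2^{-13}W$, so $(u_i,v_i)$ is free with probability at least $2^{-26}$.

This bound holds for every choice of the other samples.
Altogether, sample $i$ survives with probability at least $2^{-26}-6\varepsilon\geq2^{-27}$.
\end{proof}

\begin{theorem}\label{thm:split}
Given a feasible pair with polynomially bounded entries, Algorithm~\ref{alg:split} with high probability returns a complete splitting with $O(n\log n)$ nonzero values.
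Its running time is $O(T_{MF}\log^4n)=(m+n)^{1+o(1)}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:round}, the expectation of $W$ decreases by a constant factor in each round.
Since $W$ is a nonnegative integer and is initially polynomial in $n$, it reaches $0$ within $O(\log n)$ rounds with high probability.
At that point $(0,0)$ is feasible, which means that the current digraph is $k$-arc-connected.
The sum of the applied functions is thus a complete splitting.

Each round adds at most $n+1$ arcs, so all digraphs have $O(m+n\log n)$ arcs.
Drawing the samples takes $O(n\log n)$ time.
By Proposition~\ref{prop:prune}, a round makes a constant number of subroutine calls and takes $O(T_{MF}\log^3n)$ time.
\end{proof}

\subsection{The augmentation problem}\label{sec:main}

Finally, we combine the two phases.
If only the number of new arcs matters, we take $\alpha=\beta=0$.

\begin{algorithm}[H]
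\caption{Augment}\label{alg:main}
\begin{algorithmic}[1]
\Input A digraph $D=(V,A)$ and costs $\alpha,\beta:V\to\mathbb{R}_{\geq0}$.
\Output An augmentation of minimum size and minimum cost.
\Procedure{Augment$_k$}{$D,\alpha,\beta$}
\State $b\gets$ the in-cover of $D$ from Proposition~\ref{prop:incover}, with $V$ ordered by nonincreasing $\beta$
\State $a\gets$ the in-cover of $D^{\mathrm{rev}}$ from Proposition~\ref{prop:incover}, with $V$ ordered by nonincreasing $\alpha$
\State $W\gets\max\{a(V),b(V)\}$
\State increase $a$ and $b$ at the last vertices of their orderings so that $a(V)=b(V)=W$
\State \Return $\textsc{SplitOff}_k(D,a,b)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
With high probability, Algorithm~\ref{alg:main} returns an augmentation $y$ with $|y|=\gamma(D,k)$ that also minimizes $\sum_{u,v}(\alpha(u)+\beta(v))\,y(u,v)$ over all augmentations.
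Its running time is $O(T_{MF}\log^4n)=(m+n)^{1+o(1)}$.
\end{theorem}

\begin{proof}
The pair passed to \textsc{SplitOff} is feasible, so Theorem~\ref{thm:split} gives an augmentation $y$ with $\yout=a$, $\yin=b$ and $|y|=W$.
By Proposition~\ref{prop:incover}(i), we have $W\leq\gamma(D,k)$, as $D$ and $D^{\mathrm{rev}}$ have the same optimum.
Hence $|y|=\gamma(D,k)$.

The cost of $y$ is $\sum_v\alpha(v)a(v)+\sum_v\beta(v)b(v)$.
Let $b'$ be the indegree vector of any other augmentation; it is an in-cover with $b'(V)\geq W$.
Let $v_1,\dots,v_n$ be the ordering by $\beta$, put $Q_j=\{v_1,\dots,v_j\}$, and set $\beta(v_{n+1})=0$.
By Proposition~\ref{prop:incover}(ii) and $b(V)=W$, we have $b(Q_j)\leq b'(Q_j)$ for all $j\leq n$.
Therefore
\[
\sum_{v\in V}\beta(v)\bigl(b'(v)-b(v)\bigr)=\sum_{j=1}^n\bigl(\beta(v_j)-\beta(v_{j+1})\bigr)\bigl(b'(Q_j)-b(Q_j)\bigr)\geq0.
\]
The same argument applies to the outdegrees, so $y$ has minimum cost.
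The running time follows from Proposition~\ref{prop:incover} and Theorem~\ref{thm:split}.
\end{proof}

\begin{note}\label{note:large}
Suppose that the input numbers are bounded by an arbitrary integer $U$.
The binary search in \textsc{MinSuperset} and Algorithm~\ref{alg:split} then need $O(\log(nU))$ iterations, and we lower the failure probability of each subroutine call to $(nU)^{-C}$.
The same proofs give algorithms that make $O(\log^4(nU))$ maximum-flow computations on networks of size $O(m+n\log(nU))$, with capacities polynomial in $nU$.
\end{note}

\end{document}
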